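\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\let\rho=\varrho
\let\phi=\varphi
\let\kappa=\varkappa
\let\epsilon=\varepsilon
\newcommand{\dd}{\mathrm{d}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\supp}{supp}

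\begin{document}

\title{The exact relaxation rate of chains of rotors\\ coupled to Langevin thermostats}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a chain of rotors with a Langevin heat bath at one end or at both ends. When there is a single temperature, we show for chains of every length that the total variation distance to the invariant measure is $\exp(-(c_*+o(1))t^{a})$ as $t\to\infty$, and we compute the constant $c_*$ along with the exponent $a$. We do the same for three rotors between baths at different temperatures. For two rotors, where Cuneo and Poquet obtained a lower bound $\exp(-ct^{1/2})$ along a sequence of times, the constant is $c_*=T^{-1}(\gamma\avg{W^2}/3)^{1/2}$.
\end{abstract}

\section{Introduction and main result}\label{s:intro}

The speed at which a Hamiltonian chain coupled to stochastic heat baths approaches its steady state is decided at high energy. For oscillators whose interaction dominates the pinning, energy reaches the baths quickly and the convergence is exponential \cite{EPR,EH,RBT,Car}. In the opposite case, energy can be trapped in a fast degree of freedom which hardly feels its neighbors, and exponential convergence can fail \cite{HM,Hai}. Rotors are an extreme example of this trapping.

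For three and four rotors between two baths, an upper bound $\exp(-ct^{1/2})$ on the distance to the steady state was proved in \cite{CEP,CE}, and the exponent $1/(2\lceil n/2\rceil-2)$ was conjectured for $n$ rotors in \cite[Remark 5.3]{CE}. For two rotors and one bath, Cuneo and Poquet \cite[Theorem 1.1]{CP} proved a lower bound of the same form, with another constant and along a sequence of times. The energy decay in longer chains with friction but without noise is estimated in \cite{CEW,DLS}, and general Lyapunov criteria for subexponential lower bounds are given in \cite{BM}. These works do not identify the constant in the exponential. We determine it here, by proving upper and lower bounds which match for all large times.

We take $n$ rotors with angles $q_j\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and momenta $p_j\in\mathbb R$. On $\Omega=\mathbb T^n\times\mathbb R^n$, whose points are denoted by $x=(q,p)$, let
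\[
H(q,p)=\sum_{j=1}^n\frac{p_j^2}2+\sum_{j=1}^{n-1}W_j(r_j)~,\qquad r_j=q_{j+1}-q_j~,
\]
with smooth potentials $W_j$. We write $\avg{\,\cdot\,}$ for the mean over $\mathbb T$ and normalize $\avg{W_j}=0$. The $i$th primitive of $W_j$ with zero mean is $W_j^{[i]}$, and $W_j^{[0]}=W_j$. The set of thermostatted sites is either $\cB=\{1\}$ with $n\ge2$, or $\cB=\{1,n\}$ with $n\ge3$. The dynamics is
\begin{equation}\label{e:sde}
\dd q_j=p_j\,\dd t~,\qquad
\dd p_j=-\partial_{q_j}H\,\dd t+\ind_{j\in\cB}\big(-\gamma_jp_j\,\dd t+\sqrt{2\gamma_jT_j}\,\dd B^j_t\big)~,
\end{equation}
where $\gamma_b,T_b>0$ and the $B^b$ are independent Wiener processes. Its transition probabilities are $P^t(x,\cdot)$, and its generator is
\[
L=A+\sum_{b\in\cB}\gamma_b\big(T_b\partial_{p_b}^2-p_b\partial_{p_b}\big)~,\qquad A=\{\,\cdot\,,H\}~.
\]
The model of \cite{CP} is the case $n=2$. We impose on each bond the non-degeneracy condition used in \cite{CEP,CE}, which every non-constant analytic potential satisfies.

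\begin{assumption}\label{a:nd}
For all $j$ and all $r\in\mathbb T$, there is an $i\ge2$ such that $W_j^{(i)}(r)\neq0$.
\end{assumption}

This implies H\"ormander's parabolic bracket condition \cite{Hor}. Indeed, brackets with the drift lead from $\partial_{p_j}$ to $\partial_{q_j}$ and then to $W_j''\partial_{p_{j+1}}$, and brackets with $\partial_{q_j}$ differentiate $W_j''$. In particular, $P^t$ has a smooth density for $t>0$. We treat two situations.
\begin{itemize}
\item[(E)] The length $n$ is arbitrary and $T_b=T$ for all $b\in\cB$. Then $\pi$ denotes the Gibbs measure, with density proportional to $e^{-H/T}$.
\item[(N)] $n=3$, $\cB=\{1,3\}$, and $T_1,T_3$ are arbitrary. Then $\pi$ denotes the invariant probability measure, which exists, is unique and has a smooth density by \cite[Theorem 1.3]{CEP}.
\end{itemize}

Let $m=n$ if there is one bath and $m=\lceil n/2\rceil$ if there are two, so that no rotor is farther from the baths than rotor $m$. Put $k=2m-3$ and
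\begin{equation}\label{e:alpha}
\alpha_1=\gamma_1\,\big\langle (W_{m-1}^{[k-1]})^2\big\rangle\prod_{j=1}^{m-2}\frac{\avg{(W_j'')^2e^{-W_j/T}}}{\avg{e^{-W_j/T}}}~.
\end{equation}
With two baths, define $\alpha_n$ by the same formula with $\gamma_n$ and $W_{n-j}$ in place of $\gamma_1$ and $W_j$. Let
\[
\alpha=\begin{cases}\alpha_1&\text{for one bath,}\\ \alpha_1+\alpha_n&\text{for two baths and odd $n$,}\\ \min(\alpha_1,\alpha_n)&\text{for two baths and even $n$.}\end{cases}
\]
In case (N) the product in \eqref{e:alpha} is empty, and we define $T=(\alpha_1T_1+\alpha_3T_3)/\alpha$. In both cases $\beta=1/T$.

These quantities have a simple meaning. When the most isolated rotor has a large energy $E$, this energy behaves like a diffusion with drift $-R(E)$ and variance $2TR(E)$ per unit time, where
\[
R(E)=\alpha\,(2E)^{-k}~.
\]
For three rotors these coefficients were found in \cite{CEP}, and the power $k$ is that of \cite{CEW}. After a change of variable, such a diffusion is essentially a Brownian motion with a power-law drift, whose hitting times have tails computed by DeBlassie and Smits \cite{DS}. We use this picture only as a guide. The main difficulty is to show that no other configuration, such as a resonance between several fast rotors, gives a cheaper way of staying at high energy.

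\begin{theorem}\label{t:main}
Under Assumption~\ref{a:nd}, in both cases {\rm(E)} and {\rm(N)}, we have for every $x\in\Omega$
\[
\lim_{t\to\infty}\frac{\log\|P^t(x,\cdot)-\pi\|_{\mathrm{TV}}}{t^{1/(k+1)}}=-c_*~,\qquad
c_*=\frac{k+1}{T}\,\alpha^{\frac1{k+1}}\Big(\frac{\mathsf B}{2k}\Big)^{\frac k{k+1}}~,
\]
where $\mathsf B=\int_0^1(v(1-v))^{1/k}\dd v$. In particular, for two rotors and one bath,
\[
\|P^t(x,\cdot)-\pi\|_{\mathrm{TV}}=\exp\Big(-\frac{1+o(1)}{T}\sqrt{\gamma_1\avg{W_1^2}\,t/3}\,\Big)~,
\]
and in case {\rm(N)} the exponent is $1/2$ and $c_*=(\alpha_1+\alpha_3)^{3/2}/\big(\sqrt3\,(\alpha_1T_1+\alpha_3T_3)\big)$.
\end{theorem}

\begin{proof}
Write $a=1/(k+1)\le1/2$. Given a smooth, compactly supported $\kappa\ge0$, let
\[
u_t(x)=\mathbb E_x\exp\Big(-\int_0^t\kappa(x_s)\,\dd s\Big)~,\qquad Z(t)=\pi(u_t)~.
\]
Propositions~\ref{p:upper}, \ref{p:lower} and \ref{p:three} below show that for every $\epsilon>0$ there is a $\kappa$ such that
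\begin{equation}\label{e:Z}
|\log Z(t)+c_*t^a|\le\epsilon t^a\qquad\text{for all large }t~.
\end{equation}
Moreover, the density of $\pi$ is positive (see Lemma~\ref{l:pos} for case (N)). We deduce the theorem from these facts by an argument modeled on classical renewal theory.

Two observations hold for any $\kappa$. The first is Duhamel's formula
\begin{equation}\label{e:duh}
1=u_t(x)+\int_0^tP^s(\kappa u_{t-s})(x)\,\dd s~.
\end{equation}
For the second, note that $u$ solves the hypoelliptic equation $\partial_tu=(L-\kappa)u$. By the closed graph theorem, solutions of a hypoelliptic equation are bounded on a compact set by a multiple of their $L^1$ norm on a neighborhood. Since $u$ decreases in time, for a compact set $K$ with compact neighborhood $K'$ we get
\begin{equation}\label{e:loc}
\sup_Ku_{s+1}\le C\int_{K'}u_s\,\dd x\le C'Z(s)~,\qquad s\ge0~.
\end{equation}
Let $\Delta_x(t)=\|P^t(x,\cdot)-\pi\|_{\mathrm{TV}}$, which is non-increasing in $t$.

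\smallskip\noindent\emph{Step 1: $\Delta_x(t)\to0$ locally uniformly.}
This step does not use \eqref{e:Z}. Let $g_t(x_t)$ be the conditional probability of a tail event of the stationary process, given the path up to time $t$. Each $g_t$ is the image under $P^1$ of a function with values in $[0,1]$, so the $g_t$ are locally equicontinuous. By martingale convergence, $\pi(g_t(1-g_t))\to0$. Any limit point of $g_t$ is thus continuous and $\{0,1\}$-valued, hence constant. So the tail $\sigma$-field is trivial, and backward martingale convergence gives $\|\nu P^t-\pi\|_{\mathrm{TV}}\to0$ for all probability measures $\nu\ll\pi$. We apply this to $\nu=P^1(x,\cdot)$ and use Dini's theorem.

It follows that $P^1$ is irreducible and aperiodic. As its density is bounded below on some product of open sets, it also follows that compact sets are small.

\smallskip\noindent\emph{Step 2: the upper bound.}
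We use the theorem of Tuominen and Tweedie \cite[Theorem 2.1]{TT} (see also \cite[Theorem 1.1]{DFMS}) in the following form. Consider an irreducible aperiodic chain, the return time $\tau$ to a small set $\mathcal K$, and $c>0$. If $\mathbb E_x\sum_{j\le\tau}e^{cj^a}$ is finite everywhere and bounded on $\mathcal K$, then $e^{cj^a}\Delta_x(j)\to0$ for all $x$.

Take $\kappa$ as in \eqref{e:Z}, and put $\eta=\exp(-c_*\|\kappa\|_\infty/\epsilon)$. Choose a compact $\mathcal K$ such that $P^s(y,\mathcal K^c)\le\eta$ for $y\in\supp\kappa$ and $s\le1$. By the strong Markov property, the probability that $\tau>j$ and that the path meets $\supp\kappa$ during at least $l$ of the intervals $[i-1,i)$, $i\le j$, is at most $\eta^l$. Hence
\[
\mathbb P_x(\tau>j)\le\eta^l+e^{l\|\kappa\|_\infty}u_j(x)~.
\]
With $l=\lceil\epsilon j^a/\|\kappa\|_\infty\rceil$, \eqref{e:Z} and \eqref{e:loc} bound this by $Ce^{-(c_*-2\epsilon)j^a}$, locally uniformly in $x$. Therefore $\Delta_x(t)=O(e^{-ct^a})$ for every $c<c_*$.

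\smallskip\noindent\emph{Step 3: the lower bound.}
Fix $x$ and $\delta\in(0,1/64)$. Choose $\epsilon<c_*\delta/4$ so small that
\begin{equation}\label{e:conc}
(c_*-\epsilon)\big(\delta^a+(1-\delta)^a\big)>c_*+\epsilon~.
\end{equation}
Take $\kappa$ as in \eqref{e:Z}, and let $K=\supp\kappa\cup\{x\}$ and $U(s)=\sup_Ku_s$.

Let $\pi_s\le\pi$ be the law at time $s$ of the stationary process killed at rate $\kappa$. Its density solves the adjoint equation, which is also hypoelliptic, and its mass $Z(s)$ tends to zero. So this density tends to zero uniformly on $K'$, and for some $s_0\ge1$ the density of $\pi-\pi_{s_0}$ is bounded below on $K'$. Since $\pi_{s_0}(u_s)=Z(s+s_0)$, the first inequality in \eqref{e:loc} gives
\begin{equation}\label{e:harn}
U(s+1)\le C\big(Z(s)-Z(s+s_0)\big)~.
\end{equation}

For large $t_0$, put $\lambda=2c_*t_0^{a-1}$, and let $t$ maximize $Z(s)e^{\lambda s}$ over $s\in[t_0/2,t_0]$. The function $2v-v^a$ has derivative at least $1$ on $[1/2,1]$, so \eqref{e:Z} forces $t\ge(1-\delta/2)t_0$. Let $t'=t-s_0$. By \eqref{e:harn} and the choice of $t$,
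\begin{equation}\label{e:slow}
U(t'-s)\le CZ(t)\big(e^{\lambda(s+s_0+1)}-1\big)~,\qquad 0\le s\le\delta t'~.
\end{equation}
Subtracting from \eqref{e:duh} its integral with respect to $\pi$, we find
\[
Z(t)\le Z(t')\le U(t')+C\int_0^{t'}\Delta_x(s)\,U(t'-s)\,\dd s~.
\]
As $t_0\to\infty$ we have $\lambda\to0$, so $U(t')=o(Z(t))$ by \eqref{e:slow}. We split the integral in three.
\begin{itemize}
\item For $s\le\delta t'$ we have $\lambda s\le c_*s^a/4$. By \eqref{e:slow}, Step 2 and dominated convergence, this part is $o(Z(t))$.
\item The part $\delta t'\le s\le(1-\delta)t'$ is $o(Z(t))$ by Step 2, \eqref{e:Z}, \eqref{e:loc} and \eqref{e:conc}.
\item The remaining part is at most $C\Delta_x((1-\delta)t')$, because $U$ is integrable.
\end{itemize}
Thus $Z(t_0)\le Z(t)\le C\Delta_x((1-\delta)^2t_0)$ for all large $t_0$. Using \eqref{e:Z} and letting $\delta\to0$ completes the proof.
\end{proof}

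\section{The one-dimensional problem and a commutator identity}\label{s:prelim}

It remains to prove \eqref{e:Z}. The constant $c_*$ will appear through two dual variational problems, one for each bound.

\begin{lemma}\label{l:var}
For every $\delta>0$ there are smooth functions $\vartheta:[0,1]\to(0,1)$ and $\cE:[0,1]\to(0,\infty)$ such that $\vartheta'>0$ and
\begin{gather}
\beta\big(\vartheta'E+\vartheta(1-\vartheta)R(E)\big)\ge c_*-\delta\qquad\text{on $[0,1]$, for all }E>0~,\label{e:varup}\\
2\beta\cE(0)+\int_0^1\cL\,\dd\sigma\le c_*+\delta~,\qquad\text{where}\quad\cL=\beta\,\frac{(\cE'+R(\cE))^2}{4R(\cE)}~.\label{e:varlow}
\end{gather}
\end{lemma}
\begin{proof}
Define $\vartheta$ by $\int_0^{\vartheta(\sigma)}(v(1-v))^{1/k}\dd v=\mathsf B\sigma$, and put $w=\vartheta(1-\vartheta)$ and $\ell=Tc_*/(k+1)$. Then $\vartheta'=\mathsf Bw^{-1/k}$. The minimum of $\vartheta'E+wR(E)$ is attained at $\cE=k\ell/\vartheta'$, where $wR(\cE)=\ell$, and so it equals $Tc_*$. The function $\cE$ vanishes at $0$ and $1$, $R(\cE)$ is integrable, and $\cE'=(1-2\vartheta)R(\cE)$. Hence
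\[
T\int_0^1\cL=\int_0^1(1-\vartheta)^2R(\cE)=\int_0^1\big(wR(\cE)+(1-\vartheta)\cE'\big)=\ell+\int_0^1\vartheta'\cE=Tc_*~.
\]
It now suffices to compose $\vartheta$ and $\cE$ with $\sigma\mapsto\epsilon+(1-2\epsilon)\sigma$ for small $\epsilon$.
\end{proof}

From here to the end of \S\ref{s:lower} we are in case (E), and $\kappa$ depends only on $p$. All functions on $\Omega$ will then depend only on
\[
z=(z_0,z_1,\dots,z_{2n-2})=(p_1,r_1,p_2,\dots,r_{n-1},p_n)~.
\]
Note that $z_k=r_{m-1}$ and $z_{k+1}=p_m$. We write $H=\sum_lh_l(z_l)$ and $\partial_l=\partial_{z_l}$. The measure $\pi$ is a product measure, and the adjoint of $\partial_l$ in $L^2(\pi)$ is $\partial_l^*=\beta h_l'-\partial_l$. Omitting terms whose index is out of range, we have
\[
\{F,G\}=\sum_l\partial_lF\,(\partial_{l+1}G-\partial_{l-1}G)~,\qquad A=\sum_l(h_{l+1}'-h_{l-1}')\partial_l~.
\]
Thus $[\partial_l,A]=h_l''(\partial_{l-1}-\partial_{l+1})$. Since $A^*=-A$, this gives the two identities
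\begin{align}
\partial_{l+1}(h_l''\phi)&=\partial_{l-1}(h_l''\phi)-\partial_lA\phi+A\partial_l\phi~,\label{e:comm}\\
\partial^*_{l+1}(h_l''\phi)&=\partial^*_{l-1}(h_l''\phi)-\partial^*_lA\phi+A\partial^*_l\phi~.\label{e:comms}
\end{align}
Propagating the effect of a bath by commutators is classical \cite{Hor,EPR,EH}, and a cascade losing one power of the momentum at each step appears in \cite{DLS}. We will apply the commutators only to explicit test functions, so that the loss of derivatives is harmless.

\begin{definition}
Let $\cS^\nu$ be the space of smooth functions of $z$ which, together with all their derivatives, are $O((1+|p|)^\nu)$. Let $D_l=h_0''h_1''\cdots h_{l-1}''$, with $D_0=1$. A function is {\em $l$-admissible} if $|D_l|$ is bounded below by a positive constant on its support. We denote by $\Pi_l$ the integration of $z_0,\dots,z_l$ with respect to $\pi$.
\end{definition}

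\begin{lemma}\label{l:div}
Suppose only that none of $h_0'',\dots,h_{l-1}''$ vanishes identically.
\begin{itemize}
\item[(i)] If $\phi\in\cS^\nu$ is $l$-admissible, then $\partial_l^*\phi=\partial_0^*\tilde\phi+A\psi$, with $\tilde\phi,\psi\in\cS^{\nu+l}$ supported in $\supp\phi$. Their seminorms are bounded in terms of those of $\phi$ and of the lower bound on $|D_l|$.
\item[(ii)] If $g\in\cS^\nu$ with $\nu\ge0$, then $g-\Pi_lg=\sum_{i=0}^l\partial_i^*\phi_i$, where $\phi_i\in\cS^\nu$ is $i$-admissible.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows by induction from \eqref{e:comms} applied to $\phi/h_l''$, since $A$ and $\partial_l^*$ are differential operators which map $\cS^\nu$ to $\cS^{\nu+1}$.

For (ii), we first note that if $f\in\cS^\nu$ has zero $\pi$-mean in the variable $z_i$, then $\partial_i^*\phi=f$ has a solution in $\cS^\nu$. If $z_i$ is an angle, take $\phi=-e^{\beta h_i}\int_0^{z_i}e^{-\beta h_i}f$. If it is a momentum, take
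\[
\phi=\int_0^{\pm\infty}f(\dots,z_i+v,\dots)\,e^{-\beta z_iv-\beta v^2/2}\,\dd v~.
\]
Both signs give the same function, and the bounds follow by using the sign of $z_i$.

We may assume that $\Pi_lg=0$. For $i<l$, choose a smooth $\chi_i(z_i)$ with compact support in $\{h_i''\neq0\}$ and $\pi(\chi_i)=1$. With $\chi_l=1$ and $\Pi_{-1}g=g$, we have the telescoping sum
\[
g=\sum_{i=0}^l\chi_0\cdots\chi_{i-1}\,\big(\Pi_{i-1}g-\chi_i\Pi_ig\big)~.
\]
The $i$th parenthesis has zero mean in $z_i$, which proves (ii).
\end{proof}

We write $W=W_{m-1}(z_k)$ and $\Psi_1=D_kW^{[k-1]}$. By a {\em cutoff} we mean a smooth, compactly supported, $k$-admissible function $\eta(z_0,\dots,z_{k-1})$ with values in $[0,1]$. As $k+1$ is even, integration by parts gives
\begin{equation}\label{e:ibp}
\avg{W''W^{[2k]}}=\avg{(W^{[k-1]})^2}~,\qquad\text{and}\qquad\alpha_1=\gamma_1\,\pi(D_k^2)\,\avg{(W^{[k-1]})^2}~.
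\end{equation}
When there are two baths, each statement about bath $1$ has a mirror image about bath $n$, obtained by relabeling $j\mapsto n+1-j$. This defines $\Psi_n$. We put $m_1=m$ and $m_n=n+1-m$.

\section{Construction of the test functions}\label{s:upper}

We now bound $Z$ from above. Following an idea of Gross \cite{Gro}, we differentiate an $L^r$ norm of $u_s$ while $r$ varies. This produces an entropy and a Fisher information. As in the entropy method of \cite{GPV}, the smallness of the latter implies local equilibrium. We then estimate it sharply by means of test functions.

The function
\[
F_0=\sum_{j=1}^n\partial_{p_j}^*\Big(\frac{p_j}{1+|p|^2}\Big)
\]
tends to $\beta$ as $|p|\to\infty$. We fix $\kappa=\kappa(p)$ such that $F_0+\kappa\ge\beta/2$.

Let $\vartheta$ be as in Lemma~\ref{l:var}, and write $t=N^{2k+2}$. For $0\le s\le t$, set
\[
\theta=\vartheta(s/t)~,\qquad J(s)=\theta\log\pi(u_s^{1/\theta})~,\qquad f_s=u_s^{1/\theta}e^{-J/\theta}~,\qquad\xi_b=\partial_{p_b}\log f_s~.
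\]
The noise is additive and the drift has bounded derivatives of all positive orders. So on $[0,t]$ all space derivatives of $u$ are bounded, and $u$ is bounded below. This justifies the integrations by parts that follow. From $\partial_su=(L-\kappa)u$ we obtain
\begin{equation}\label{e:f}
\partial_sf=Lf-\frac{\Xi+\dot J}{\theta}f~,\qquad\Xi=\dot\theta\log f+\theta(1-\theta)\sum_b\gamma_bT\xi_b^2+\kappa~.
\end{equation}
Since $\pi(f_s)=1$, we have $-\dot J=\pi(f\Xi)$. Moreover $J(0)=0$, and $\log Z(t)\le J(t)$ by Jensen's inequality. In terms of the probability measure $\mu=f_{\sigma t}\,\dd\sigma\,\dd\pi$ on $[0,1]\times\Omega$, this reads
\begin{equation}\label{e:gross}
-N^{-2}\log Z(t)\ge N^{2k}\mu(\Xi)~.
\end{equation}
We want a lower bound on the $\liminf$ of the right-hand side. For the rest of the section we may therefore restrict $N\to\infty$ to a sequence along which it converges to a finite limit.

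At each time, the three terms of $\Xi$ have non-negative means, and $\pi(f(\log f)_-)\le1$. Hence
\begin{equation}\label{e:apriori}
\mu(\xi_b^2)+\mu(\kappa)+\mu(|\Xi|)+\mu(|\dot J|)\le CN^{-2k}~,\qquad\mu(\log f)\le CN^2~.
\end{equation}
For $\beta'<\beta$, the entropy inequality gives
\begin{equation}\label{e:ent}
\pi(f_s\log f_s)\ge\beta'\,\pi\big(f_s|p|^2/2\big)-C_{\beta'}~.
\end{equation}
So with $y=p/N$, the law of $(\sigma,y)$ under $\mu$ is tight. Passing to a subsequence, we assume that it converges to a probability measure $\lambda$.

Let $\psi(\sigma,z)$ be smooth and compactly supported. We have $\mu(\partial_{p_b}^*\psi)=\mu(\xi_b\psi)$. Testing \eqref{e:f} against $\psi$ yields
\[
\mu(A\psi)=-\sum_b\gamma_bT\mu(\xi_b\partial_{p_b}\psi)-\mu\Big(\frac{\Xi+\dot J}\theta\psi\Big)+O(t^{-1}\|\psi\|_{C^1})~.
\]
By \eqref{e:apriori}, we conclude that
\begin{equation}\label{e:weak}
|\mu(\partial_{p_b}^*\psi)|+|\mu(A\psi)|\le CN^{-k}\|\psi\|_{C^1}~.
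\end{equation}
Consider now a family of uniformly $l$-admissible functions $\phi$, supported in $\{|p|\le CQ\}$ with $Q\ge1$, such that $\phi$ and $\partial_\sigma\phi$ are bounded in $\cS^\nu$. Then Lemma~\ref{l:div}(i) and \eqref{e:weak} give
\begin{equation}\label{e:cost}
|\mu(\partial_l^*\phi)|\le CQ^{\max(\nu+l,0)}N^{-k}~.
\end{equation}

We call {\em test function} a function of the form $\phi(\sigma,p/N,z_0,\dots,z_k)$, where $\phi$ is smooth, compactly supported and independent of $N$. It is bounded in $\cS^0$ and supported in $\{|p|\le CN\}$. It does not depend on $r_j$ for $j\ge m$, and $p_1,\dots,p_{m-1}$ are bounded on its support. Consequently
\begin{equation}\label{e:fast}
A\phi=Ny_m\partial_k\phi+\phi_1~,
\end{equation}
where $\phi_1$ and $\partial_\sigma\phi_1$ are bounded in $\cS^0$ and supported in $\supp\phi$. No non-resonance condition is needed here.

\begin{lemma}\label{l:le}
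Let $g(\sigma,y)$ and $F(z_0,\dots,z_{k-1})$ be smooth and compactly supported. Then $\mu(gF)\to\lambda(g)\pi(F)$. If $g$ is supported in $\{y_m\ne0\}$, then also $\mu(gFG)\to\lambda(g)\pi(F)\avg G$ for every smooth $G(z_k)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:div}(ii), $F-\pi(F)=\sum_{l<k}\partial_l^*\phi_l$ with $l$-admissible $\phi_l\in\cS^0$. We have $g\,\partial_l^*\phi_l=\partial_l^*(g\phi_l)+O(1/N)$, and $\mu(\partial_l^*(g\phi_l))=O(N^{l-k})$ by \eqref{e:cost}. This proves the first claim. For the second, write $G-\avg G=\tilde G'$. By \eqref{e:weak} and \eqref{e:fast} applied to the test function $gF\tilde G/y_m$, we get $\mu(gF\tilde G')=O(1/N)$.
\end{proof}

\begin{lemma}\label{l:tip}
For $\lambda$-almost every $(\sigma,y)$, there is a $b\in\cB$ such that $y_{m_b}\neq0$.
\end{lemma}
\begin{proof}
Let $j<m$. If $g$ is supported in $\{y_j\ne0\}$, the product $gF$ of Lemma~\ref{l:le} vanishes for large $N$, so $\lambda(g)=0$. Together with its mirror image, this shows that almost surely $y_j=0$ whenever $j$ is not one of the $m_b$. It remains to prove that $\lambda(y=0)=0$.

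Let $j\le m$ and $\phi=p_j/(1+|p|^2)\in\cS^{-1}$. Choose a smooth $(k+1)$-admissible function $X(r_1,\dots,r_{m-1})$ with $\pi(X)=1$. Then
\[
\partial_{p_j}^*\phi=\partial^*_{2j-2}(X\phi)+(1-X)\,\partial_{p_j}^*\phi~,
\]
where $2j-2\le k+1$. The last term is in $\cS^0$ and is annihilated by $\Pi_k$, so Lemma~\ref{l:div}(ii) applies to it. The sites $j>m$ are treated by reflection. Hence $F_0$ is a finite sum of terms $\partial_l^*\phi_l$, with $\phi_l\in\cS^\nu$ $l$-admissible, $\nu\le0$ and $\nu+l\le k$, and of mirror images of such terms.

Let $\chi\ge0$ be smooth, compactly supported and equal to $1$ on the unit ball. Commuting $\chi(p/Q)$ with $\partial_l^*$ costs $O(1/Q)$, so \eqref{e:cost} gives
\[
\frac\beta2\,\mu(|p|\le Q)\le\mu\big(\chi(p/Q)(F_0+\kappa)\big)\le C\big(Q^kN^{-k}+Q^{-1}+N^{-2k}\big)~.
\]
Taking $Q=\epsilon N$, we obtain $\lambda(|y|<\epsilon)\le C\epsilon^k$.
\end{proof}

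\begin{lemma}\label{l:fisher}
If $g(\sigma,y)\ge0$ is smooth with compact support in $\{y_m\neq0\}$, then
\[
\liminf_{N\to\infty}N^{2k}\gamma_1T\,\mu(g\xi_1^2)\ge\beta\alpha_1\,\lambda(gy_m^{-2k})~.
\]
\end{lemma}
\begin{proof}
Let $\phi$ be a $k$-admissible test function and $0\le l\le k$. We integrate \eqref{e:comms} against $\mu$ and insert \eqref{e:fast}. The terms $\mu(\partial_{l-1}^*(h_l''\phi))$ and $\mu(\partial_l^*\phi_1)$ are $O(N^{l-k})$ by \eqref{e:cost}. The term $\mu(A\partial_l^*\phi)$ is $O(N^{-k})$ by \eqref{e:weak}, since $\partial_l^*\phi$ is bounded in $C^1$. Thus
\[
N^{k-l-1}\mu\big(\partial_{l+1}^*(h_l''\phi)\big)=-N^{k-l}\mu\big(\partial_l^*(y_m\partial_k\phi)\big)+O(1/N)~.
\]
We use this with $D_l(y_m\partial_k)^{k-l}\phi$ in place of $\phi$, for $l=k,\dots,0$. As $\partial_kD_l=0$ for $l\le k$, as $k+1$ is even, and as $\partial_{k+1}^*=\beta Ny_m-\partial_{k+1}$, the result is
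\begin{equation}\label{e:key}
\beta\mu(y_mD_kW''\phi)=N^k\mu\big(\xi_1\,(y_m\partial_k)^{k+1}\phi\big)+O(1/N)~.
\end{equation}
Let $\eta$ be a cutoff, and choose
\[
\phi=\beta g\,\eta\,y_m^{-2k-1}D_kW^{[2k]}~.
\]
Then $(y_m\partial_k)^{k+1}\phi=g\eta\bar\xi$, with $\bar\xi=\beta y_m^{-k}\Psi_1$. By \eqref{e:key}, Lemma~\ref{l:le} and \eqref{e:ibp}, both $N^k\mu(g\eta\bar\xi\xi_1)$ and $\mu(g\eta\bar\xi^2)$ converge to
\[
\beta^2\lambda(gy_m^{-2k})\,\pi(\eta D_k^2)\,\avg{(W^{[k-1]})^2}~.
\]
We conclude by using $N^{2k}\xi_1^2\ge\eta\,(2N^k\xi_1\bar\xi-\bar\xi^2)$ and letting $\eta$ increase to $\ind_{D_k\ne0}$.
\end{proof}

\begin{proposition}\label{p:upper}
In case {\rm(E)}, with $\kappa$ as above, $\limsup_{t\to\infty}t^{-a}\log Z(t)\le-c_*$.
\end{proposition}
\begin{proof}
We have $t^a=N^2$ and $N^{2k}\dot\theta=N^{-2}\vartheta'$. For the first term of $\Xi$ we use \eqref{e:ent}. For the second we use Lemma~\ref{l:fisher} and its mirror image, with $g$ increasing to $\vartheta(1-\vartheta)\ind_{y_{m_b}\neq0}$. This gives
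\[
\lim N^{2k}\mu(\Xi)\ge\beta\int\Big(\vartheta'\frac{|y|^2}2+\vartheta(1-\vartheta)\sum_{b:\,y_{m_b}\neq0}\alpha_b\,y_{m_b}^{-2k}\Big)\dd\lambda~.
\]
By Lemma~\ref{l:tip} and the definition of $\alpha$, the sum is almost surely at least $\alpha|y|^{-2k}=R(|y|^2/2)$. By \eqref{e:varup}, the right-hand side is then at least $c_*-\delta$. Since $\delta$ is arbitrary, \eqref{e:gross} proves the claim.
\end{proof}

\section{Construction of the trial density}\label{s:lower}

To bound $Z$ from below, we build a density in which rotor $m$ has a prescribed large velocity $\omega(s)$ while the other rotors remain thermalized. Let $\cB'=\{b\in\cB:m_b=m\}$. Reflecting the chain if necessary, we may assume that $\alpha=\sum_{b\in\cB'}\alpha_b$. For $b\notin\cB'$ we redefine $\Psi_b=0$.

We write $p_m=\omega+\zeta$. In this section $z_{k+1}$ stands for $\zeta$, and $H$, $A$, $\cS^\nu$ are given by the formulas of \S\ref{s:prelim} in these shifted variables. The true Hamiltonian is $H+\omega\zeta+\omega^2/2$, and the true Liouville operator is
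\[
A_\omega=A+\omega\cD~,\qquad\cD=\partial_{q_m}=\partial_k-\partial_{k+2}=\{\,\cdot\,,\zeta\}~.
\]
Identity \eqref{e:comm} also holds for $A_\omega$. Let $\avg{\,\cdot\,}$ denote the average over $q_m$, so that $\bar H=\avg H$ is $H$ without the bonds adjacent to $m$. Let $M$ be the probability density proportional to $e^{-\beta\bar H}$. Then $\sum_b\gamma_b\int\Psi_b^2M=\alpha$. Finally, let $\cG=\bigcup_\nu M\cS^\nu$, and write $\cO(\omega^\nu)$ for a finite sum $\sum_{i\le\nu}\omega^iG_i$ with $G_i\in\cG$.

We start with an approximate Gibbs state in the rotating frame. The normal form below is a formal version of that of \cite{CEW}, and effective Hamiltonians of this kind are familiar from prethermalization \cite{ADHH}.

\begin{lemma}\label{l:gibbs}
There is a $\hat\rho=M+\cO(\omega^{-1})$ such that $\int\hat\rho=1$ and
\[
A_\omega\hat\rho=\cO(\omega^{-2k-3})~,\qquad(T\partial_{p_b}+p_b)\hat\rho=\omega^{-k}\Psi_bM+\cO(\omega^{-k-1})\quad(b\in\cB)~.
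\]
\end{lemma}
\begin{proof}
We work with formal series in $1/\omega$. Let $\cF_l$ be the space of smooth functions which are polynomial in the momenta and depend only on the $z_i$ with $|i-k-1|\le l$. It is closed under Poisson brackets, and $A\cF_l\subset\cF_{l+1}$.

Let $X=\sum_{l\ge1}\omega^{-l}X_l$ and $\mathrm{ad}=\{\,\cdot\,,X\}$. The coefficient of $\omega^{1-l}$ in $e^{\mathrm{ad}}(\omega\zeta+H)$ is $K_l-\cD X_l$. Here $K_1=H$, and for $l\ge2$, $K_l$ is a combination of iterated brackets of $H$ or $\zeta$ with $X_1,\dots,X_{l-1}$. By induction $K_l-\avg{K_l}\in\cF_l$, and we choose $X_l\in\cF_l$ such that $\cD X_l=K_l-\avg{K_l}$. Then $e^{\mathrm{ad}}(\omega\zeta+H)$ commutes with $\zeta$. Since $e^{\mathrm{ad}}$ preserves brackets, the series $I=e^{-\mathrm{ad}}\zeta=\sum_{l\ge0}\omega^{-l}I_l$ satisfies $A_\omega I=0$. We have
\[
I_0=\zeta~,\qquad I_1=H-\bar H~,\qquad I_l\in\cD X_l+\cF_{l-1}~,\qquad\cD I_{l+1}=-AI_l~.
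\]

Put $J_l=\partial_{k+1-l}I_l$ for $l\le k+1$. Then $J_0=1$, and $\avg{J_l}=0$ for $l\ge1$. As $I_l$ does not depend on $z_i$ for $i\le k-l$,
\[
\cD J_{l+1}=-[\partial_{k-l},A]I_l=h_{k-l}''J_l~.
\]
Hence $J_1=W'$, $J_2=W$, and finally $J_{k+1}=D_kW^{[k-1]}=\Psi_1$. Together with the mirror image of this computation, and with $I_l\in\cF_l$, this shows that for every $b\in\cB$ the series $\partial_{p_b}I$ equals $\omega^{-k-1}\Psi_b$ plus lower powers of $\omega$.

The formal series
\[
e^{-\beta(H+\omega\zeta-\omega I)}=e^{-\beta\bar H}\exp\Big(\beta\sum_{l\ge2}\omega^{1-l}I_l\Big)
\]
has coefficients in $\cG$ and is annihilated by $A_\omega$. The operator $T\partial_{p_b}+p_b$ multiplies it by $\omega\,\partial_{p_b}I$. We obtain $\hat\rho$ by dividing it by its formal integral and discarding the powers below $\omega^{-2k-3}$.
\end{proof}

Next we compute the currents at the baths that are needed to change $\omega$. Let $\eta_1$ be a cutoff and $\eta_n$ the mirror image of a cutoff, such that $\tilde\alpha=\sum_b\gamma_b\int\eta_b\Psi_b^2M>0$.

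\begin{lemma}\label{l:current}
There are $\rho'=\cO(\omega^k)$ and $\Phi_b=\omega^{k+1}\tilde\alpha^{-1}\gamma_b\eta_b\Psi_bM+\cO(\omega^k)$ such that
\[
(\partial_\zeta-\partial_\omega)\hat\rho=A_\omega\rho'+\sum_b\partial_{p_b}\Phi_b+\cO(\omega^{-2})~.
\]
\end{lemma}
\begin{proof}
We claim that for $k$-admissible $G\in\cG$ and $0\le l\le k+1$,
\[
\partial_l(D_lG)=\partial_0\big((-\omega\cD)^lG+\cO(\omega^{l-1})\big)+A_\omega\cO(\omega^{l-1})~.
\]
This follows by induction from \eqref{e:comm} for $A_\omega$, with $\phi=D_lG$. Indeed, for $l\le k$ we have $A_\omega(D_lG)=D_l(\omega\cD G+\tilde G)$, where $\tilde G=A(D_lG)/D_l\in\cG$ is $k$-admissible.

Take $l=k+1$ and $G=\eta_1D_kW^{[2k]}g(\zeta)M$, and put $\Theta_1=\eta_1D_k^2W''W^{[2k]}$. If $n\in\cB'$, use the mirror image as well. With $\Theta=\tilde\alpha^{-1}\sum_{b\in\cB'}\gamma_b\Theta_b$, we obtain
\begin{equation}\label{e:zeta}
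\Theta\,\partial_\zeta(gM)=\sum_b\partial_{p_b}\big(\omega^{k+1}\tilde\alpha^{-1}\gamma_b\eta_b\Psi_b\,gM+\cO(\omega^k)\big)+A_\omega\cO(\omega^k)~.
\end{equation}
The function $\Theta$ does not depend on $\zeta$, and $\int\Theta M=1$ by \eqref{e:ibp}.

Suppose next that $G\in\cG$ has zero integral at each fixed $\zeta$. We apply both parts of Lemma~\ref{l:div} to $G/M$ and the Hamiltonian $\bar H$, first in the variables $z_0,\dots,z_k$ and then, if $m<n$, in mirror form in the variables to the right of $\zeta$. This gives $G=\bar A\rho_0+\sum_b\partial_{p_b}\phi_b$, with $\rho_0,\phi_b\in\cG$ and $\bar A=\{\,\cdot\,,\bar H\}$. Now $\avg{\bar A\rho_0}=\bar A\avg{\rho_0}=\avg{A\avg{\rho_0}}$. So $G-A\avg{\rho_0}-\sum_b\partial_{p_b}\phi_b$ has zero average, and it equals $\cD\rho_1$ for some $\rho_1\in\cG$. In other words,
\begin{equation}\label{e:rest}
G=A_\omega\big(\avg{\rho_0}+\omega^{-1}\rho_1\big)+\sum_b\partial_{p_b}\phi_b-\omega^{-1}A\rho_1~.
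\end{equation}

Finally, let $G\in\cG$ have zero total integral. By the one-dimensional solution in the proof of Lemma~\ref{l:div}, its $\zeta$-marginal is that of $\partial_\zeta(gM)$ for some $g(\zeta)$ with $gM\in\cG$. Then \eqref{e:rest} applies to $G-\Theta\,\partial_\zeta(gM)$. Adding \eqref{e:zeta}, we represent $G$ in the required form, up to a remainder $\omega^{-1}G'$ with $G'\in\cG$ and $\int G'=0$.

We have $(\partial_\zeta-\partial_\omega)\hat\rho=\partial_\zeta M+\omega^{-1}G_1+\cO(\omega^{-2})$ with $\int G_1=0$. We apply the above first to $\partial_\zeta M$, with $g=1$, and then to $G_1+G'$. The second application carries a factor $\omega^{-1}$, so it does not affect the leading term of $\Phi_b$.
\end{proof}

\begin{proposition}\label{p:lower}
In case {\rm(E)}, $\liminf_{t\to\infty}t^{-a}\log Z(t)\ge-c_*$.
\end{proposition}
\begin{proof}
Let $\cE$ be as in Lemma~\ref{l:var}. Put $t=N^{2k+2}$, $y=\sqrt{2\cE}$ and $\omega(s)=Ny(s/t)$, so that $\dot\omega=O(N^{-2k-1})$ and $\ddot\omega=O(N^{-4k-3})$. Let $\chi$ be a bump function, equal to $1$ near the origin, evaluated at the vector of shifted momenta divided by $\log N$. Define
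\[
\rho_s=\chi^2(\hat\rho+\dot\omega\rho')~,\qquad j_b=\chi^2\dot\omega\,\Phi_b~,
\]
and regard these as functions of $s$ and of the original variables. For large $N$ we have $\rho_s=(1+o(1))\chi^2M$ uniformly, and $\kappa=0$ on the support of $\rho_s$. Because of the Gaussian factor in $M$, all terms below that contain a derivative of $\chi$ have integrals smaller than any power of $N$.

In the original variables, $\partial_s$ acts on $\hat\rho$ and $\rho'$ as $\dot\omega(\partial_\omega-\partial_\zeta)$. By Lemma~\ref{l:current}, up to derivatives of $\chi$, the error $\mathcal R=(\partial_s+A_\omega)\rho+\sum_b\partial_{p_b}j_b$ is $\chi^2$ times
\[
A_\omega\hat\rho+\dot\omega\,\cO(\omega^{-2})+\ddot\omega\rho'+\dot\omega^2(\partial_\omega-\partial_\zeta)\rho'~.
\]
Thus $\|\mathcal R\|_{L^1}=O(N^{-2k-3})=o(1/t)$, uniformly in $s$.

Let $v_s=\log(u_{t-s}+Z(t))$, so that $|v|\le1+|\log Z(t)|$ and $v_t\ge0$. Where $\kappa=0$, we have $\partial_sv=-Lv-\sum_b\gamma_bT(\partial_{p_b}v)^2$. With $\tilde j_b=j_b+\gamma_b(T\partial_{p_b}+p_b)\rho$, integration by parts gives
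\begin{align}
\frac{\dd}{\dd s}\int\rho v&=\int\mathcal Rv+\sum_b\int\big(\tilde j_b\,\partial_{p_b}v-\gamma_bT\rho\,(\partial_{p_b}v)^2\big)\notag\\
&\le\int\mathcal Rv+\sum_b\int_{\rho>0}\frac{\tilde j_b^2}{4\gamma_bT\rho}~.\label{e:hj}
\end{align}
By Lemmas~\ref{l:gibbs} and \ref{l:current}, and since $\dot\omega\rho'$ is of order $N^{-k-1}$, the last sum equals $N^{-2k}(\tilde\cL(s/t)+o(1))$, where
\[
\tilde\cL=\frac\beta4\sum_b\gamma_b\int\Big(\frac{\cE'y^k\eta_b}{\tilde\alpha}+y^{-k}\Big)^2\Psi_b^2M~.
\]

The mass of $\rho_0$ is $1+o(1)$. After normalization, its entropy relative to $\pi$ is $N^2(\beta\cE(0)+o(1))$. Since $\pi(e^{v_0})=2Z(t)$, the entropy inequality gives
\[
\frac{\int\rho_0v_0}{\int\rho_0}\le\log(2Z(t))+N^2\big(\beta\cE(0)+o(1)\big)~.
\]
Combining this with the integral of \eqref{e:hj} over $[0,t]$, we arrive at
\[
(1-o(1))\,|\log Z(t)|\le N^2\Big(\beta\cE(0)+\int_0^1\tilde\cL\,\dd\sigma+o(1)\Big)~.
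\]
When $\eta_1$ increases to $\ind_{D_k\neq0}$, and similarly for $\eta_n$, we have $\tilde\alpha\to\alpha$ and $\tilde\cL\to\cL$ uniformly. The claim now follows from \eqref{e:varlow}.
\end{proof}

\section{Three rotors with two temperatures}\label{s:three}

In case (N) we have $k=1$. As $\pi$ is not explicit, we use super- and subsolutions, which we construct by the averaging method of \cite{CEP,CP}. We first prove the positivity used in \S\ref{s:intro}.

\begin{lemma}\label{l:pos}
The density of $\pi$ is positive everywhere.
\end{lemma}
\begin{proof}
Let $\rho(q,p)$ be the value of this density at $(q,-p)$. Let $\tilde L$ be the generator of the process $\tilde x_t$ obtained by changing the sign of the friction in \eqref{e:sde}. Stationarity reads $\tilde L\rho=-(\gamma_1+\gamma_3)\rho\le0$, so $\rho(x)\ge\mathbb E_x\rho(\tilde x_t)$. By the support theorem \cite{SV}, the support of the law of $\tilde x_t$ is the closure of the set reached at time $t$ when the noises are replaced by smooth controls. The friction can be absorbed in the controls, so this set is the same as in case (E). By Step 1 of the proof of Theorem~\ref{t:main} in case (E), it meets the open set $\{\rho>0\}$ for large $t$.
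\end{proof}

Let $\cD=\partial_{q_2}$, let $\avg{\,\cdot\,}$ be the average over $q_2$, and put
\[
V_1=W_1(r_1)~,\quad V_3=W_2(r_2)~,\quad V=V_1+V_3~,\quad X=p_1V_1+p_3V_3~,\quad E=\frac{p_2^2}2+V~.
\]
Then $LE=-\cD X$. With $L_\partial=\sum_b(p_b\partial_{q_b}-\gamma_bp_b\partial_{p_b}+\gamma_bT_b\partial_{p_b}^2)$, the operator $L_\theta=e^{-\theta E}Le^{\theta E}$ is
\[
L_\theta=p_2\cD+\mathcal M-(\cD V)\partial_{p_2}~,\qquad\mathcal M=L_\partial+\sum_b(\cD V_b)\partial_{p_b}-\theta\,(\cD X)~.
\]
Fix $\epsilon_0>0$ with $2\epsilon_0\max(T_1,T_3)<1$, and let $Y=(1+p_2^2)^{-2}e^{\epsilon_0(p_1^2+p_3^2)}$. For $\theta$ in a bounded set, a direct computation gives
\begin{equation}\label{e:Y}
L_\theta Y\le\big(C-c(p_1^2+p_3^2)\big)Y\le C'(1+p_2^2)^{-2}-4Y~.
\end{equation}

\begin{lemma}\label{l:g}
There is a function $g=1+g_1/p_2+g_2/p_2^2+g_3/p_2^3$, where the $g_i$ are polynomials in $(\theta,p_1,p_3)$ with smooth coefficients in $q$, such that for bounded $\theta$ and $|p_2|\ge1$,
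\begin{align*}
|g-1|+(1+|\cD X|)\,|\partial_\theta g|&\le C|p_2|^{-1/2}(1+Y)~,\\
|L_\theta g-\alpha\theta(T\theta-1)p_2^{-2}|&\le C|p_2|^{-5/2}(1+Y)~.
\end{align*}
\end{lemma}
\begin{proof}
The function $L_\partial X=-\sum_b(p_b^2\cD V_b+\gamma_bp_bV_b)$ equals $\cD X_1$ for some $X_1$ with zero average. Put
\[
g_1=\theta X~,\qquad g_2=-\theta X_1-\frac\theta2\big(V_1^2+V_3^2+\avg{V^2}\big)+\frac{\theta^2}2X^2~.
\]
Then $\cD g_1+\mathcal M1=0$ and $\cD g_2+\mathcal Mg_1=0$, so $L_\theta g$ has no terms of order $1$ or $p_2^{-1}$. The coefficient of $p_2^{-2}$ is $\cD g_3+\mathcal Mg_2+g_1\cD V$. Integrating by parts in $q_2$, and recalling that $\sum_b\gamma_bT_b\avg{V_b^2}=\alpha T$, we find
\begin{align*}
\avg{L_\partial g_2}&=\theta^2\avg{XL_\partial X}+\theta^2\alpha T+\theta\avg{V\cD X}~,\\
\textstyle\sum_b\avg{\cD V_b\,\partial_{p_b}g_2}&=-\theta\alpha+\theta^2\textstyle\sum_b\avg{XV_b\cD V_b}~,\\
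-\theta\avg{g_2\cD X}&=-\theta^2\avg{XL_\partial X}-\theta^2\textstyle\sum_b\avg{XV_b\cD V_b}~,\\
\avg{g_1\cD V}&=-\theta\avg{V\cD X}~.
\end{align*}
These add up to $\alpha\theta(T\theta-1)$, and we choose $g_3$ so that the coefficient equals this constant. The bounds follow because every polynomial in $(p_1,p_3)$ is at most $Ce^{\epsilon_0(p_1^2+p_3^2)/8}\le C'|p_2|^{1/2}(1+Y)$.
\end{proof}

\begin{proposition}\label{p:three}
In case {\rm(N)}, for every $\epsilon>0$ there is a $\kappa$ such that \eqref{e:Z} holds.
\end{proposition}
\begin{proof}
Let $\delta>0$ be small, take $\vartheta$ and $\cE$ from Lemma~\ref{l:var}, and write $t=N^4$.

\smallskip\noindent\emph{Upper bound.}
Let $G=1+\chi(p_2)(g-1)+Y$, where the smooth function $\chi:\mathbb R\to[0,1]$ vanishes on a large interval around $0$ and equals $1$ near infinity. For $\theta\in[0,\beta]$, $G$ is then comparable to $1+Y$, and $|\partial_\theta G|\le CG$. We claim that $\kappa$ can be chosen so that
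\begin{equation}\label{e:super}
(L_\theta-\kappa)G\le-(1-\delta)\frac{\alpha\theta(1-T\theta)}{1+p_2^2}\,G
\end{equation}
for all $\theta$ in the compact subset $\beta\vartheta([0,1])$ of $(0,\beta)$. For large $|p_2|$, this holds with $\kappa=0$ by Lemma~\ref{l:g} and \eqref{e:Y}. For bounded $p_2$ and large $p_1^2+p_3^2$, it holds with $\kappa=0$ by the first inequality in \eqref{e:Y}. On the remaining compact set we take $\kappa$ large.

Now let $\theta=\beta\vartheta(s/t)$ and $U_s=e^{\theta E-\lambda s}G$, with $\lambda=(1-\delta)(c_*-\delta)N^{-2}-C/t$. We use \eqref{e:super}, and \eqref{e:varup} at the energy $(1+p_2^2)/(2N^2)$. As $E-(1+p_2^2)/2$ is bounded, we get $\partial_sU\ge(L-\kappa)U$ if $C$ is large. Hence $U_{t-s}(x_s)\exp(-\int_0^s\kappa)$ is a positive supermartingale. Since $U_0$ is bounded below,
\[
u_t(x)\le C(x)\,e^{-(1-\delta)(c_*-\delta)\sqrt t}
\]
with $C(x)$ locally bounded. In particular $Z(t)\to0$, and \eqref{e:duh} gives $Z(t)=\int_t^\infty\pi(\kappa u_s)\,\dd s$. This proves the upper bound in \eqref{e:Z}.

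\smallskip\noindent\emph{Lower bound.}
For bounded $\theta$, large $|p_2|$ and $i\in\{1,4\}$, Lemma~\ref{l:g} and \eqref{e:Y} give
\begin{equation}\label{e:sub}
|g-1|\le\frac{1+Y}4~,\qquad L_\theta(g-iY)\ge\frac{\alpha\theta(T\theta-1)}{p_2^2}-C|p_2|^{-5/2}+3Y~.
\end{equation}

We first bring the energy to the level $N^2\cE(0)$. Take $\theta=2\beta$ and $U=e^{2\beta E}(g-4Y)$. If $E_1$ is large, then on $\{E\ge E_1\}$ we have $\kappa=0$, $LU\ge0$ and $U\le2e^{2\beta E}\ind_{Y<1/3}$. Fix a point $x^*$ in this set with $U(x^*)\ge4e^{2\beta E_1}$. Start the process at $x^*$, and stop it when $E$ leaves $(E_1,N^2\cE(0))$, which happens almost surely because $u_t(x^*)\to0$. The stopped process $U(x_s)$ is a local submartingale that is bounded above. By optional stopping, the exit takes place at a point with $E=N^2\cE(0)$ and $Y<1/3$ with probability at least $e^{-2\beta\cE(0)N^2}$.

From such a point we follow the path $\cE$. Restart the clock, and for a constant $\Lambda$ put
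\[
w=\frac E{N^2}-\cE(s/t)~,\qquad\theta=-2\Lambda w~,\qquad\Phi=\Lambda w^2+\int_{s/t}^1(\cL+\delta)\,\dd\sigma~,\qquad U=e^{-N^2\Phi}(g-Y)~.
\]
Consider the tube $|w|\le w_0$, where $w_0<\min\cE$. There, $\theta$ is bounded and does not depend on $p_1,p_3$, and $|(\partial_s+L)\theta|\le CN^{-2}(1+|\cD X|)$. So Lemma~\ref{l:g} and \eqref{e:sub} yield, for large $N$,
\[
e^{N^2\Phi}(\partial_s+L)U\ge N^{-2}\big(\cL+\delta-\theta\cE'+\theta(T\theta-1)R(\cE+w)\big)-CN^{-5/2}~.
\]
The minimum of $-\theta\cE'+\theta(T\theta-1)R$ over $\theta\in\mathbb R$ is $-\beta(\cE'+R)^2/(4R)$. Hence the parenthesis is at least $\delta/2$ if $w_0$ is small, independently of $\Lambda$. Thus $U$ is a local submartingale in the tube for large $N$.

Let $S=\int_0^1\cL+\delta$, and choose $\Lambda$ so that $\Lambda w_0^2>S$. We have $U\ge\frac13e^{-N^2S}$ initially, $U\le2$ in the tube, and $U\le2e^{-N^2\Lambda w_0^2}$ when $|w|=w_0$. By optional stopping, the process stays in the tube up to time $t$ with probability at least $\frac17e^{-N^2S}$.

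In both stages the path stays where $\kappa=0$. By \eqref{e:varlow}, we get $u_t(x^*)\ge\frac17e^{-(c_*+2\delta)\sqrt t}$ for large $t$, and \eqref{e:loc} gives the lower bound in \eqref{e:Z}.
\end{proof}

\begin{remark}
Theorem~\ref{t:main} does not cover chains with $n\ge4$ and $T_1\ne T_n$, since \S\ref{s:upper} and \S\ref{s:lower} rely on the Gibbs measure. We do not expect an equally simple formula in that case. Heuristically, two neighboring fast rotors can lock together and be driven by the hotter bath, which may be cheaper than exciting one of them alone. We have not proved this. Note also that Propositions~\ref{p:upper} and \ref{p:lower} only require the potentials to be non-constant. In case (E), Assumption~\ref{a:nd}, which the lower bound of \cite{CP} does not need, serves only to pass from $Z$ to the total variation distance.
\end{remark}

\end{document}
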